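\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\hfill\rule{0.5em}{0.5em}\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\LARGE\bf Global Stability Analysis of Three-Dimensional Shear Flows\\ beyond the Energy Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the global stability of laminar flows in channels and pipes. For general three-dimensional perturbations, the best known sufficient condition is that the Reynolds number be below the Reynolds--Orr energy threshold. We add to the energy a saturated function of finitely many local projections of the velocity, and treat first the linearized equations, then the Navier--Stokes equations. This proves that plane Couette, plane Poiseuille, Hagen--Poiseuille and Taylor--Couette flows all remain globally exponentially stable strictly above their energy thresholds. The result covers Leray--Hopf solutions of any size. The margin and the decay rate do not depend on the spatial periods, which may be infinite. This uniform margin is not computed, but for plane Couette flow in a family of three-dimensional boxes we raise the threshold explicitly from $82.7$ to $85$.
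\end{abstract}

\section{Introduction}

Deciding whether a laminar flow recovers from every disturbance is one of the oldest questions of fluid mechanics. The linearized equations do not answer it: plane Couette flow is linearly stable at every Reynolds number $R$ \cite{romanov}, and yet it becomes turbulent. The relevant quantity is the global stability threshold $R_G$, below which all perturbations decay.

The classical lower bound on $R_G$ is due to Reynolds and Orr \cite{orr,serrin}. It is the largest value $R_E$ for which the kinetic energy of every perturbation decreases. In three dimensions, $R_E\approx82.65$ for plane Couette flow \cite{joseph66,busse}, $R_E\approx49.6$ for plane Poiseuille flow and $R_E\approx81.5$ for pipe flow \cite{carmi}. Weighted energies go further, but only for perturbations with an imposed symmetry \cite{josephbook} or of small size \cite{kaiser}.

Goulart and Chernyshenko \cite{gc} proposed polynomial functionals of finitely many modes and of the remaining energy. They showed that such a functional exists slightly above $R_E$ if the flow is assumed to be globally stable there. Fuentes, Goluskin and Chernyshenko \cite{fgc} computed functionals of this kind for two-dimensional Couette flow with given periods. Further results on two-dimensional Couette and Poiseuille flows appear in \cite{iligaray,darrow}. Two problems are left open in \cite{fgc}. The first is to pass $R_E$ for three-dimensional Couette or pipe flow. The second is to handle arbitrary periods, since the number of modes grows with the domain. To our knowledge, neither has been solved.

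A related technique has been developed in control theory \cite{sg}. To analyze a drilling pipe, Barreau, Gouaisbaut and Seuret \cite{bgs} add to an energy a quadratic form in finitely many projections of the state, and bound the remainder with Bessel's inequality. They first certify the linear system by a Linear Matrix Inequality (LMI). They then keep the same functional and absorb the nonlinearity through quadratic constraints.

We use this scheme to solve both problems, with two new ingredients. First, the projections are taken around every point of the domain, so their number does not depend on the periods. Second, the quadratic form is saturated, which turns the cubic Navier--Stokes term into a quadratic one. Where the saturation is active, one more projection, which measures the local distortion of the mean flow, takes over. It is a local version of the background method of Hopf, Doering and Constantin \cite{dc}. Separate mechanisms for small and large amplitudes also underlie the functionals of \cite{gc,darrow}.

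Theorem~\ref{th:lin} provides the functional for the linear system. Theorem~\ref{th:main} shows that $R_G>R_E$ unless the linearized equations have a neutral mode at $R_E$. Corollary~\ref{co:main} concludes that $R_G>R_E$ for every parallel flow in a channel or a circular pipe, and for every Taylor--Couette flow. Theorem~\ref{th:ex} gives an explicit bound.

Sections~\ref{s:model} and~\ref{s:pb} present the model and the problem. Section~\ref{s:lin} treats the linear system and Section~\ref{s:nl} the nonlinear one. Section~\ref{s:ex} contains the examples. Two technical lemmas are proved in the Appendix.

\textbf{Notations:} $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the $L^2$ norm and inner product on the set where their arguments are defined. Convolutions, Fourier transforms and spectra refer to the variable $x$ only. The letter $C$ denotes constants which may depend on the laminar flow and on objects already chosen, but never on the periods or on the perturbation.

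\section{Model Description}\label{s:model}

\subsection{Laminar flows}

The fluid fills $\Omega=\R^n\times\omega\subset\R^d$, whose points are written $(x,y)$. We consider two kinds of geometry:
\begin{enumerate}
\item channels, where $\omega=(0,1)$, $d\in\{2,3\}$ and $n=d-1$;
\item pipes, where $\omega$ is a disc or an annulus centered at $0$, $d=3$ and $n=1$.
\end{enumerate}
For a vector $v$, we write $v_h\in\R^n$ for its component along $x$ and $v_\nu$ for its wall-normal component, which is radial in a pipe. In a pipe, $A$ is the operator that averages a vector field over the rotations about the axis. In a channel, $A$ is the identity. A field is \emph{symmetric} if $Av=v$.

A \emph{laminar flow} is a symmetric field $U\in C^\infty(\bar\omega;\R^d)$ with $U_\nu=0$. It is \emph{parallel} if $U=U_1(y)e_1$. It is a \emph{Taylor--Couette flow} if $\omega$ is an annulus and $U=(a+br^{-2})\,re_\theta$ with $b\ne0$. Let $S$ be the symmetric part of $\nabla U$. In the Cartesian or cylindrical frame, $S$ only couples the normal direction with the tangential directions $\tau$:
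\begin{equation}\label{eq:S}
\bar v\cdot Sv=2\sum_\tau S_{\tau\nu}\re(v_\tau\bar v_\nu).
\end{equation}

\subsection{Perturbations}

In viscous units, a perturbation $u$ of the flow $RU$ obeys
\begin{equation}\label{eq:NS}
u_t+u\cdot\nabla u+R\,(U\cdot\nabla u+u\cdot\nabla U)+\nabla p=\Delta u,\qquad \dv u=0,\qquad u|_{\partial\Omega}=0.
\end{equation}
A \emph{box} is a product $M=\prod_{i=1}^n\R/L_i\mathbb Z$ with $L_i\in(0,\infty]$, where an infinite period stands for a factor $\R$. Functions on $M$ are identified with periodic functions on $\R^n$. Let $\V_M$ be the space of divergence-free fields in $H^1_0(M\times\omega;\R^d)$. Poincar\'e's inequality on $\omega$ gives $\|u\|\le C\|\nabla u\|$ on $\V_M$. We set
\[
E(u)=\tfrac12\|u\|^2,\qquad D_R(u)=\|\nabla u\|^2+R\langle u,Su\rangle,\qquad
\Lambda_R\varphi=\Delta\varphi+R\Big(U\cdot\nabla\varphi-\sum_i\varphi_i\nabla U_i\Big).
\]

A \emph{solution} is a weakly continuous map $u:[0,\infty)\to L^2(M\times\omega)$, belonging to $L^2_{loc}([0,\infty);\V_M)$, such that
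\begin{align}
\langle u(t),\varphi\rangle-\langle u(0),\varphi\rangle&=\int_0^t\langle u,\Lambda_R\varphi+u\cdot\nabla\varphi\rangle,\label{eq:weak}\\
E(u(t))+\int_s^tD_R(u)&\le E(u(s)).\label{eq:energy}
\end{align}
In \eqref{eq:weak}, $\varphi$ is any smooth divergence-free field with compact support in $M\times\bar\omega$ that vanishes on the walls and has zero integral. Inequality \eqref{eq:energy} is required for $s=0$ and almost every $s>0$, and for all $t\ge s$. This class contains the Leray--Hopf solutions with the strong energy inequality, whether the flux or the mean pressure gradient is held fixed. No regularity or uniqueness is assumed.

\section{Problem Statement}\label{s:pb}

The energy threshold $R_E>0$ is the largest $R$ such that $D_R\ge0$ on $\V_M$ for every box. We assume that it is finite, since otherwise there is nothing to improve. We write $D=D_{R_E}$ and $\Lambda=\Lambda_{R_E}$.

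\begin{definition}
The flow is \textbf{uniformly globally stable} at $R$ if there exist $\gamma\ge1$ and $\mu>0$ such that, for every box and every solution,
\begin{equation}\label{eq:decay}
\forall t\ge0,\qquad\|u(t)\|\le\gamma e^{-\mu t}\|u(0)\|.
\end{equation}
The threshold $R_G$ is the supremum of the $R_*$ such that this holds at every $R\in[0,R_*)$.
\end{definition}

This is stronger than global asymptotic stability, so a lower bound on $R_G$ also bounds the usual threshold of every box. Inequality \eqref{eq:energy} gives $R_G\ge R_E$, and the problem is to decide whether $R_G>R_E$. There is one evident obstruction.

\begin{definition}
A \textbf{neutral mode} is a smooth solution $(u,p)=e^{i\lambda t+i\xi\cdot x}(v(y),p_0(y))$ of \eqref{eq:NS} without the term $u\cdot\nabla u$, at $R=R_E$, with $\lambda\in\R$, $\xi\in\R^n$ and $v\ne0$.
\end{definition}

\subsection{Critical modes of the energy}

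For $\xi\in\R^n$, let $\V_\xi$ be the space of $v\in H^1_0(\omega;\mathbb C^d)$ such that $e^{i\xi\cdot x}v$ is divergence-free. Set
\[
|v|_\xi^2=\|\nabla_yv\|^2+|\xi|^2\|v\|^2,\qquad D^\xi(v)=|v|^2_\xi+R_E\int_\omega\bar v\cdot Sv .
\]
Taking a box in which $e^{i\xi\cdot x}$ is periodic shows that $D^\xi\ge0$ on $\V_\xi$. In any box, Plancherel's formula expresses $D(u)$ as the sum or integral of $D^\xi(\hat u(\xi))$. By rotation invariance, $A$ preserves $\V_\xi$ and is an orthogonal projection for $\|\cdot\|$, $|\cdot|_\xi$ and $D^\xi$. Let $\K_\xi\subset\V_\xi$ be the kernel of $D^\xi$, and let $\K=\{(\xi,v):v\in\K_\xi,\ \|v\|=1\}$. The next lemma is proved in the Appendix.

\begin{lemma}\label{le:crit}
\begin{enumerate}
\item There exist $0<k_0\le k_1$ such that $D^\xi(v)\ge\frac12|v|_\xi^2$ for $v\in\V_\xi$ if $|\xi|>k_1$, or if $|\xi|\le k_0$ and $v$ is symmetric. In particular, $Av=0$ for $v\in\K_0$.
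\item If $v^j\in\V_{\xi^j}$, $\|v^j\|=1$ and $D^{\xi^j}(v^j)\to0$, then a subsequence of $(\xi^j,v^j)$ converges in $\R^n\times L^2$ to a point of $\K$. Hence $\K$ is compact and each $\K_\xi$ has finite dimension.
\item If $v\in\K_\xi$, then $u=e^{i\xi\cdot x}v$ is smooth up to the walls, and there is a smooth $q=e^{i\xi\cdot x}q_0(y)$ such that
\begin{equation}\label{eq:EL}
\Delta u=R_ESu+\nabla q .
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{Local projections}

Let $\D$ be the space of real divergence-free fields in $C_c^\infty(\Omega)$. A \emph{test field} is a finite sum of convolutions $\vartheta*\varphi$, where $\varphi\in\D$ and $\vartheta$ is a real Schwartz function on $\R^n$. For a smooth field $\varphi$ that decreases rapidly in $x$, and for $x\in M$, define
\[
u[\varphi](x)=\int_\Omega u(x+x',y)\cdot\overline{\varphi(x',y)}\,dx'dy,\qquad
B[\varphi](x)=\int_\Omega(u\otimes u)(x+x',y):\nabla\varphi(x',y)\,dx'dy .
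\]
The same notation is used componentwise for a finite family $\Phi$ of fields. Minkowski's inequality gives
\begin{equation}\label{eq:young}
\|u[\varphi]\|_{L^2(M)}\le C\|u\|,\qquad\|B[\varphi]\|_{L^1(M)}\le C\|u\|^2 .
\end{equation}
Fields of $\D$ have zero integral, so their periodized translates can be used in \eqref{eq:weak}. Integrating over the translations against $\vartheta$, we find that along a solution
\begin{equation}\label{eq:proj}
\partial_t\,u[\varphi](x)=u[\Lambda_R\varphi](x)+B[\varphi](x)
\end{equation}
for every test field $\varphi$ and every $x$. The pressure does not appear in this identity.

\section{Exponential Stability of the Linear System}\label{s:lin}

At $R=R_E$, the energy fails to decrease strictly only on $\K$. This section corrects the defect when the term $B$ is dropped from \eqref{eq:proj}.

\subsection{A quadratic functional valid in every box}

\begin{theo}\label{th:lin}
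Assume that there is no neutral mode. Then there exist a finite family $\Phi$ of test fields, a real symmetric matrix $P$ and a constant $C$ such that, for every box and every $u\in\V_M$,
\begin{equation}\label{eq:lin}
2\int_Mu[\Phi]^\top P\,u[\Lambda\Phi]\,dx\le-4\|\nabla u\|^2+C\,D(u).
\end{equation}
\end{theo}

\begin{remark}
For small $\delta>0$, the functional $E+\delta\int_Mu[\Phi]^\top Pu[\Phi]\,dx$ is then a strict Lyapunov functional of the linearized system. It is a translation-invariant analogue of the functional of \cite{bgs}, and the correction acts as in hypocoercivity \cite{villani}. The first step of the proof follows Rantzer's proof of the Kalman--Yakubovich--Popov lemma \cite{rantzer}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:lin}]
For a family $\Phi=(\varphi_j)$, possibly complex, and a Hermitian matrix $P$, set
\[
T_\xi v=\big(\langle v,\hat\varphi_j(\xi)\rangle\big)_j,\qquad
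T'_\xi v=\big(\langle v,\widehat{\Lambda\varphi_j}(\xi)\rangle\big)_j,\qquad
\Theta^\xi(v)=2\re\,(T_\xi v)^*PT'_\xi v .
\]
The Fourier transforms of $u[\Phi]$ and $u[\Lambda\Phi]$ are $T_\xi\hat u(\xi)$ and $T'_\xi\hat u(\xi)$. The function $\Theta$ is continuous on $\R^n\times L^2(\omega)$, and $|\Theta^\xi(v)|\le C\|v\|^2$.

\textit{An LMI at one wavenumber:} Fix $\xi$ with $\K_\xi\neq\{0\}$. Each $\varphi\in\D$ defines a linear form
\[
(v,v')\mapsto\langle v,\widehat{\Lambda\varphi}(\xi)\rangle-\langle v',\hat\varphi(\xi)\rangle
\]
on the finite-dimensional space $\K_\xi\times\K_\xi$. Choose a finite family in $\D$ whose forms span all the others, and let $T,T'$ be the restrictions of $T_\xi,T'_\xi$ to $\K_\xi$. Suppose that $T'v=Tv'$, and put $u=e^{i\xi\cdot x}v$ and $u'=e^{i\xi\cdot x}v'$. The smooth field
\[
F=\Delta u-R_E(U\cdot\nabla u+u\cdot\nabla U)-u'
\]
is orthogonal to $\D$, so it is a gradient by de Rham's theorem. This has two consequences.

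First, $T$ is injective. Indeed, if $v=0$, then $u'$ is curl-free, divergence-free and zero on the walls, so an integration by parts gives $|v'|_\xi=0$.

Second, $T'v=i\lambda Tv$ is impossible with $v\ne0$ and $\lambda$ real. Take $v'=i\lambda v$. If $\xi_j\ne0$ for some $j$, then $F=\partial_jF/(i\xi_j)=\nabla\big(F_j/(i\xi_j)\big)$. If $\xi=0$, then $\nabla F_j=\partial_jF=0$ for $j\le n$, so $F_h$ is constant. Since $Av=0$ by Lemma~\ref{le:crit}, we have $AF=0$, so this constant is zero and the potential of $F$ depends only on $y$. In both cases $v$ would give a neutral mode.

We claim that some Hermitian $P$ satisfies
\begin{equation}\label{eq:LMI}
T^*PT'+T'^*PT\prec0 .
\end{equation}
Otherwise, the separation theorem gives a nonzero $X\succeq0$ on $\K_\xi$ with $T'XT^*+TXT'^*=0$. Let $W$ be the range of $X$. As $T^*$ is onto, $T'W\subset TW$, so $T'=TJ$ on $W$ for a linear map $J:W\to W$. As $T$ is injective, $JX+XJ^*=0$ on $W$. Thus $X^{-1/2}JX^{1/2}$ is skew-Hermitian on $W$, and $J$ has an imaginary eigenvalue. This has just been excluded.

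\textit{All critical wavenumbers:} By \eqref{eq:LMI} and the compactness of $\K$, the function $\Theta$ built above is negative at every point of $\K$ whose wavenumber lies in some neighborhood of $\xi$. Cover the compact set $Z=\{\xi:\K_\xi\ne\{0\}\}$ by finitely many such neighborhoods $O_l$, with functions $\Theta_l$. Choose $\hat\vartheta_l\in C_c^\infty(O_l)$ such that $\sum_l|\hat\vartheta_l|^2>0$ on $Z$. Convolving the $l$-th family with $\vartheta_l$ multiplies $\Theta_l$ by $|\hat\vartheta_l|^2$. The union of the convolved families, with a block-diagonal $P$, therefore gives a function $\Theta$ that is negative on all of $\K$.

\textit{All wavenumbers:} There is an integer $j\ge1$ such that
\[
\Theta^\xi(v)\le-j^{-1}\|v\|^2+jD^\xi(v)\qquad\text{for all }\xi\in\R^n,\ v\in\V_\xi .
\]
If not, there are unit vectors $v^j\in\V_{\xi^j}$ violating this inequality for each $j$. Since $\Theta$ is bounded on unit vectors, $D^{\xi^j}(v^j)\to0$. Lemma~\ref{le:crit} then gives a point of $\K$ where $\Theta\ge0$, a contradiction.

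\textit{Conclusion:} Apply Plancherel's formula, use $\|\nabla u\|^2\le D(u)+C\|u\|^2$ and multiply $P$ by a large constant. Splitting the fields into real and imaginary parts gives \eqref{eq:lin}.
\end{proof}

\subsection{Absence of neutral modes}

The assumption of Theorem~\ref{th:lin} can be checked without computing any eigenfunction, by a flux argument of Eliassen--Palm type \cite{ep}.

\begin{lemma}\label{le:neutral}
Parallel flows and Taylor--Couette flows have no neutral mode.
\end{lemma}

\begin{proof}
Let $(u,p)$ be a neutral mode, taken at $t=0$. In a pipe we may assume, by rotation invariance, that it has a single azimuthal wavenumber $m$. The energy identity gives $D^\xi(v)=0$. Hence \eqref{eq:EL} holds, and $q$ can be taken with the same wavenumbers as $u$. Eliminating $\Delta u$ gives, in the Cartesian or cylindrical frame,
\begin{equation}\label{eq:skew}
i\sigma u+Ju+\nabla\varpi=0,\qquad\varpi=p-q .
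\end{equation}
Here $\sigma$ is real, and $J$ is a real skew-symmetric matrix with a single pair of entries that may be nonzero:
\[
\begin{array}{lll}
\text{parallel flow:}&\sigma=\lambda+R_E\,\xi_1U_1,&J_{1\nu}=\frac12R_E\,\partial_\nu U_1,\\[2pt]
\text{Taylor--Couette flow:}&\sigma=\lambda+R_E\,m(a+br^{-2}),&J_{\theta\nu}=R_E(2a+br^{-2}).
\end{array}
\]
Multiplying \eqref{eq:skew} by $\bar u$ and taking real parts gives $\dv\re(\varpi\bar u)=0$. The components of this flux depend only on the normal coordinate and vanish at the wall. Therefore $\re(\varpi\bar u_\nu)=0$ everywhere. A tangential component of \eqref{eq:skew} reads
\begin{equation}\label{eq:tang}
i\sigma u_\tau+J_{\tau\nu}u_\nu+i\kappa_\tau\varpi=0,
\end{equation}
where $\kappa_\tau$ is $\xi_j$ or $m/r$. Multiplying by $\bar u_\nu$ and taking imaginary parts gives $\sigma\re(u_\tau\bar u_\nu)=0$. By \eqref{eq:S}, $\bar u\cdot Su=0$ wherever $\sigma\ne0$.

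It remains to consider the set $\{\sigma=0\}$. For a parallel flow with $\xi_1\ne0$, it is a level set of $U_1$, so $S=0$ almost everywhere on it. If $\xi_1=0$, then \eqref{eq:tang} gives $u_\nu\partial_\nu U_1=0$ on it. For a Taylor--Couette flow with $m\ne0$, it contains at most one radius. If $m=0$, then \eqref{eq:tang} gives $(2a+br^{-2})u_\nu=0$ on it, so $u_\nu=0$ almost everywhere on it.

In every case $\bar u\cdot Su=0$ almost everywhere. Then $0=D^\xi(v)=|v|_\xi^2$, a contradiction.
\end{proof}

\section{Global Stability of the Nonlinear System}\label{s:nl}

Along \eqref{eq:NS}, the derivative of the quadratic functional contains a cubic term, which dominates at large amplitude. We therefore use functions of the projections whose gradient is bounded.

\begin{definition}
A \textbf{saturated functional} is a map $G(u)=\int_Mg(u[\Psi](x))\,dx$, where $\Psi$ is a finite family of test fields and $g$ is a $C^1$ function with $g(0)=0$ and $|\nabla g(a)|\le C\min(|a|,1)$. Neither $\Psi$ nor $g$ depends on the box.
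\end{definition}

Saturated functionals form a vector space. Define
\[
\Lie_RG(u)=\int_M\nabla g(u[\Psi])\cdot\big(u[\Lambda_R\Psi]+B[\Psi]\big)\,dx,\qquad\Lie=\Lie_{R_E}.
\]
By \eqref{eq:young}, the integrand has $L^1$ norm at most $C\|u\|^2$. Hence \eqref{eq:proj} and Fubini's theorem give $G(u(t))-G(u(s))=\int_s^t\Lie_RG(u)$ along every solution. Again by \eqref{eq:young},
\begin{equation}\label{eq:G}
|G(u)|\le C\|u\|^2,\qquad|\Lie_RG(u)-\Lie G(u)|\le C|R-R_E|\,\|u\|^2 .
\end{equation}

\subsection{Main result}

\begin{theo}\label{th:main}
For a laminar flow, the following statements are equivalent.
\begin{enumerate}
\item There is no neutral mode.
\item There exist a saturated functional $G$ and $\eta,c>0$ such that, in every box, $V=E+G$ satisfies $\frac14\|u\|^2\le V(u)\le\|u\|^2$ and
\begin{equation}\label{eq:V}
V(u(t))+c\int_s^t\|\nabla u\|^2\le V(u(s))
\end{equation}
for $|R-R_E|\le\eta$, for every solution, and for all $s,t$ as in \eqref{eq:energy}.
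\item $R_G>R_E$.
\end{enumerate}
\end{theo}

Together with Lemma~\ref{le:neutral}, this yields the following unconditional statement.

\begin{coro}\label{co:main}
Every parallel laminar flow and every Taylor--Couette flow satisfies $R_G>R_E$.
\end{coro}

\begin{remark}
The difficulty lies in the uniformity. Slightly above $R_E$, the background method bounds the energy per unit volume. In a long box, this still allows localized structures of large amplitude, for which the linearization is of no use. The two lemmas below control such structures wherever they are.
\end{remark}

\subsection{Control of large local amplitudes}

Fix an even Schwartz function $\theta\ge0$ on $\R^n$ with integral $1$ and spectrum in the unit ball. Let $\theta_\ell=\ell^{-n}\theta(\cdot/\ell)$. For a measurable $h:M\to[0,1]$, the function $h_\ell=\theta_\ell*h$ satisfies
\begin{equation}\label{eq:h}
0\le h_\ell\le1,\qquad|\nabla h_\ell|\le C/\ell,
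\end{equation}
and has spectrum in $\{|\xi|\le1/\ell\}$. No constant below depends on $h$.

The next lemma is proved in the Appendix. It says that the Reynolds stress drives the local mean flow at a rate equal to the local viscous dissipation, up to errors that are small or controlled by $D$.

\begin{lemma}\label{le:mean}
For every $\eps>0$, there exist $\varphi_0\in\D$ and $\ell_0\ge1$ such that, for each $\ell\ge\ell_0$, the test field $\psi=\theta_\ell*\varphi_0$ satisfies
\begin{align}
\|u[\psi]\|^2+\|u[\Lambda\psi]\|^2&\le C\,D(u),\label{eq:far}\\
\int_Mh\,B[\psi]\,dx&\le-\int_{M\times\omega}h_\ell|\nabla u|^2+\eps\|\nabla u\|^2+C\,D(u)\label{eq:stress}
\end{align}
for every box, every $u\in\V_M$ and every measurable $h:M\to[0,1]$.
\end{lemma}

We now switch this projection on only where the perturbation is large.

\begin{lemma}\label{le:large}
Let $\Phi$ be a finite family of test fields, let $z=u[\Phi]$, and let $r,\eps>0$. There is a saturated functional $G_2$ such that, for every box and every $u\in\V_M$,
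\begin{equation}\label{eq:large}
\Lie G_2(u)\le-\int_{\{|z|>r\}}|z|^2dx+\eps\|\nabla u\|^2+C\,D(u).
\end{equation}
\end{lemma}

\begin{proof}
\textit{Detection of large amplitudes:} For $\ell\ge1$, let $\mathcal P_\ell\subset\R^n$ be a finite set such that each point of the ball of radius $\ell$ is within distance $1/\ell$ of $\mathcal P_\ell$. Let $h:M\to[0,1]$ be measurable and satisfy
\begin{equation}\label{eq:switch}
h(x)=1\quad\text{whenever }|z(x+p)|\ge r/2\text{ for some }p\in\mathcal P_\ell .
\end{equation}
We claim that, with $C_1$ independent of $\ell$,
\begin{equation}\label{eq:detect}
\int_{\{|z|>r\}}|z|^2dx\le C_1\Big(\int_{M\times\omega}h_\ell|\nabla u|^2+\ell^{-1}\|\nabla u\|^2\Big).
\end{equation}
Let $k(x')$ be the supremum of $\|\Phi(\tilde x,\cdot)\|+\|\nabla_x\Phi(\tilde x,\cdot)\|$ over $|\tilde x-x'|\le1$. This function decreases rapidly. Set
\[
\zeta(x)=\int_{\R^n}k(x')\,\|u(x+x',\cdot)\|_{L^2(\omega)}\,dx'.
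\]
Then $|z(x)|\le\zeta(x)$, and $|\nabla z|\le\zeta(x)$ on the unit ball around $x$. Moreover $\|\zeta\|\le C\|\nabla u\|$. By \eqref{eq:h}, $h_\ell(x)\le h_\ell(x+x')+C|x'|/\ell$. The Cauchy--Schwarz inequality in $x'$ and Poincar\'e's inequality on $\omega$ then give
\begin{equation}\label{eq:zeta}
\int_Mh_\ell\,\zeta^2dx\le C\int_{M\times\omega}h_\ell|\nabla u|^2+C\ell^{-1}\|\nabla u\|^2 .
\end{equation}
Let $x$ satisfy $|z(x)|>r$. There are two cases.
\begin{itemize}
\item Suppose that $|z|\ge r/2$ on the ball of radius $1/\ell$ around $x$. By \eqref{eq:switch}, $h=1$ on the ball of radius $\ell$ around $x$. Hence $h_\ell(x)\ge c_0$, where $c_0=\int_{|x'|\le1}\theta$ is positive because $\theta$ is analytic and nonnegative.
\item Otherwise, $|z(\tilde x)|<|z(x)|/2$ at some $\tilde x$ with $|\tilde x-x|\le1/\ell$. Then $|z(x)|\le2|z(x)-z(\tilde x)|\le2\zeta(x)/\ell$.
\end{itemize}
In both cases $|z(x)|^2\le(c_0^{-1}h_\ell(x)+4\ell^{-2})\zeta(x)^2$, and \eqref{eq:detect} follows from \eqref{eq:zeta}.

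\textit{Choice of the functional:} Let $\eps_1=\eps/(4C_1)$. Apply Lemma~\ref{le:mean} with $\eps_1$ and fix $\ell\ge\max(\ell_0,1/\eps_1)$. Set
\[
m=u[\psi],\qquad a(x)=\big(m(x),\,(z(x+p))_{p\in\mathcal P_\ell}\big).
\]
Then $a=u[\Psi]$, where $\Psi$ consists of $\psi$ and of translates of $\Phi$. By \eqref{eq:young}, there is $\eps_2>0$ such that $\eps_2\|B[\Psi]\|_{L^1}\le\eps_1\|\nabla u\|^2$ for all boxes and all $u$. Since $1/s$ is not integrable at $0$, there is a smooth $H:[0,\infty)\to[0,1]$ with
\[
H=0\text{ near }0,\qquad H=1\text{ on }[r/2,\infty),\qquad|sH'(s)|\le\eps_2 .
\]
Define $G_2(u)=C_1\int_Mm\,H(|a|)\,dx$. The gradient of $a\mapsto mH(|a|)$ is bounded and vanishes near $0$, so $G_2$ is saturated.

\textit{Derivative:} The function $h=H(|a|)$ satisfies \eqref{eq:switch}, and
\[
\frac{\Lie G_2}{C_1}=\int_Mh\,B[\psi]+\int_Mh\,u[\Lambda\psi]+\int_MmH'(|a|)\frac{a}{|a|}\cdot u[\Lambda\Psi]+\int_MmH'(|a|)\frac a{|a|}\cdot B[\Psi].
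\]
The first term is bounded by \eqref{eq:stress}. Since $h\le C|a|$ and $|H'|\le C$, inequalities \eqref{eq:young} and \eqref{eq:far} bound the sum of the next two by
\[
C\|u\|\,D(u)^{1/2}\le\eps_1\|\nabla u\|^2+C\,D(u).
\]
Since $|mH'(|a|)|\le\eps_2$, the last one is at most $\eps_1\|\nabla u\|^2$. Therefore
\[
\Lie G_2\le-C_1\int_{M\times\omega}h_\ell|\nabla u|^2+3C_1\eps_1\|\nabla u\|^2+C\,D(u),
\]
and \eqref{eq:detect} gives \eqref{eq:large}.
\end{proof}

\subsection{Construction of the Lyapunov functional}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\textit{1) implies 2):} Take $\Phi$ and $P$ from Theorem~\ref{th:lin}, and let $z=u[\Phi]$. Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $r>0$, set
\[
g_1(z)=\chi(|z|/r)\,z^\top Pz,\qquad G_1(u)=\int_Mg_1(z)\,dx .
\]
With $C$ independent of $r$, we have $|\nabla g_1|\le C\min(|z|,r)$ and $|\nabla g_1-2Pz|\le C|z|\mathbf 1_{|z|>r}$. By \eqref{eq:lin} and \eqref{eq:young}, there is $C_2>0$, independent of $r$, such that
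\[
\Lie G_1\le-4\|\nabla u\|^2+C\,D(u)+C_2\|z\mathbf 1_{|z|>r}\|\,\|\nabla u\|+C_2r\|\nabla u\|^2 .
\]
Choose $r=1/C_2$. Young's inequality gives
\[
\Lie G_1\le-2\|\nabla u\|^2+\frac{C_2^2}{4}\int_{\{|z|>r\}}|z|^2dx+C\,D(u).
\]
Let $G_2$ be given by Lemma~\ref{le:large} with $\eps=4/C_2^2$. Then $G_3=G_1+\frac14C_2^2G_2$ satisfies, for some $C_3$,
\[
\Lie G_3(u)\le-\|\nabla u\|^2+C_3D(u)
\]
in every box and for $u$ of any size. Put $G=\delta G_3$, with $\delta>0$ so small that $\delta C_3\le1$ and $|G|\le\frac14\|u\|^2$. Using \eqref{eq:G} and $D\ge0$, we get
\[
-D_R(u)+\Lie_RG(u)\le-\big(\delta-C|R-R_E|\big)\|\nabla u\|^2 .
\]
With \eqref{eq:energy}, this proves \eqref{eq:V} for $c=\delta/2$ and $\eta$ small.

\textit{2) implies 3):} Let $|R-R_E|\le\eta$ and write $V(t)=V(u(t))$. By Poincar\'e's inequality, $V(t)+2\mu\int_s^tV\le V(s)$, with $\mu>0$ independent of the box. Thus $Y(s)=\int_s^\infty V$ satisfies $2\mu Y(0)\le V(0)$, and $Y'\le-2\mu Y$ almost everywhere. Moreover $V(t)\le V(0)$ for all $t$, and $V(t)\le\int_{t-1}^tV\le Y(t-1)$ for $t\ge1$. This proves \eqref{eq:decay}. The energy method covers $R<R_E$, so $R_G\ge R_E+\eta$.

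\textit{3) implies 1):} Suppose that a neutral mode exists, and take a compact box in which it is periodic. Its real part or its imaginary part is a solution $u^*$ of the linearized system that does not tend to $0$. Let $u^\eps$ be a Leray--Hopf solution at $R_E$, with periodic pressure and initial value $\eps u^*(0)$. By \eqref{eq:energy}, $u^\eps/\eps$ is bounded in $L^\infty(0,t;L^2)\cap L^2(0,t;\V_M)$ for each $t$. The nonlinear term in its weak formulation is $O(\eps)$. It therefore converges weakly to the unique solution $u^*$ of the linear problem. If $R_G>R_E$, then $u^*$ inherits \eqref{eq:decay}, a contradiction.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{The classical flows}

Corollary~\ref{co:main} applies to plane Couette, plane Poiseuille and Hagen--Poiseuille flows. None of the three values quoted in the introduction is therefore the global stability threshold, even in an infinite channel or pipe. The same holds for Taylor--Couette flow, for every radius ratio and every non-rigid rotation. With $d=2$, the corollary shows that Orr's value $177.2$ for Couette flow can be exceeded by a margin common to all periods.

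These margins come from compactness arguments, and we have no numerical value for them. In a fixed box, the same two mechanisms can be used one after the other, and the calculation can be done by hand.

\subsection{An explicit bound for plane Couette flow}

Let $d=3$ and $U=ye_1$, so that $R$ is based on the gap and on the velocity difference of the walls. The spanwise period $L_2=2$ is almost the one that minimizes the energy threshold.

\begin{theo}\label{th:ex}
Let $0<L_1\le2$, $L_2=2$ and $0<R\le85$. Then $u=0$ is Lyapunov stable in $L^2$, and every solution converges to it exponentially. In each of these boxes, $D_R$ takes negative values as soon as $R\ge82.9$.
\end{theo}

As in \cite{bgs}, the proof uses Bessel's inequality and a practical stability estimate. The splitting of each Fourier mode is that of \cite{busse}. Giving less weight to the streamwise velocity is a classical device for streamwise-independent perturbations \cite{josephbook}.

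\begin{proof}
Integrals are normalized by the volume. Write $u_3=u_\nu$, $\rho=R/\pi^2\le8.613$ and
\[
I_\beta(u)=\int(1+\beta\cos2\pi y)\,u_1u_3,\qquad\text{so that}\qquad D_R(u)=\|\nabla u\|^2+RI_0(u).
\]
These forms are diagonal in $\xi$. Split $u=u^{(0)}+u^{(1)}+u^{(2)}+u^{(3)}$ into four classes of wavenumbers:
\[
(0)\ \ \xi=0;\qquad(1)\ \ \xi=(0,\pm\pi);\qquad(2)\ \ \xi_1=0,\ |\xi_2|\ge2\pi;\qquad(3)\ \ |\xi_1|\ge\pi .
\]
On these classes, $\|\nabla u\|^2/\|u\|^2$ is at least $\pi^2$, $2\pi^2$, $5\pi^2$ and $2\pi^2$ respectively. In class $0$ we have $u_3=0$, so $I_\beta=0$.

Consider one mode with $|\xi|^2=\pi^2K>0$. Let $v\in H_0^2(0,1)$ be its normal component and $s$ its horizontal component orthogonal to $\xi$. Its component along $\xi$ is $iv'/|\xi|$. Then $\|\nabla u\|^2=\pi^2(X+Y)$, where
\[
\pi^2X=|\xi|^{-2}\|v''\|^2+2\|v'\|^2+|\xi|^2\|v\|^2,\qquad\pi^2Y=\|s'\|^2+|\xi|^2\|s\|^2 .
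\]
Define $\tau\ge0$ by $\|v'\|^2=\pi^2(\|v\|^2+\tau^2)$. Wirtinger's inequality $\|v''\|\ge2\pi\|v'\|$ and Poincar\'e's inequality give
\begin{equation}\label{eq:XY}
X\ge(4/K+2+K)\|v\|^2+(4/K+2)\tau^2,\qquad Y\ge(1+K)\|s\|^2 .
\end{equation}

\textit{Class 3:} Here $K\ge1$ and $c=|\xi_1|/|\xi|$ satisfies $c^2\ge1/K$. Poincar\'e's inequality for $e^{ity}v$, for all real $t$, gives $|\im\langle v',v\rangle|\le\pi\tau\|v\|$. Hence
\[
|I_0|\le\|v\|\Big(\frac{c\,\tau}{\sqrt K}+\sqrt{1-c^2}\,\|s\|\Big)
\le\frac{X+Y}2\left(\frac{\frac{c^2}{4+2K}+\frac{1-c^2}{1+K}}{4/K+2+K}\right)^{1/2}.
\]
The last fraction is largest for $c^2=1/K$, and is then at most $1/25$. Indeed, with $K=2+t$ and $t\ge-1$, this amounts to $13+37t+82t^2+26t^3+2t^4\ge0$, and the left side is at least $13+37t+56t^2>0$.

Next, $\|u_h\|^2=\|s\|^2+(\|v\|^2+\tau^2)/K$, so \eqref{eq:XY} gives $X+Y\ge(1+K)\|u_h\|^2+(3/K+1+K)\|v\|^2$. The product of the two coefficients is at least $10$. Thus $\|u_1\|\|v\|\le(X+Y)/(2\sqrt{10})$, and
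\begin{equation}\label{eq:c3}
|I_0|\le0.1\,(X+Y),\qquad|I_{0.09}|\le0.1143\,(X+Y).
\end{equation}

\textit{Class 2:} Here $u_1=s$ and $K\ge4$, so $X\ge7\|v\|^2$ and $Y\ge5\|s\|^2$. For $\beta\ge0$, this gives
\begin{equation}\label{eq:c2}
|I_\beta|\le0.0846\,(1+\beta)(X+Y).
\end{equation}

\textit{Class 1:} Let $v_k,s_k$ be the projections of $v$ and $s=u_1$ on $\sqrt2\sin k\pi y$. Then
\[
X=\sum_k(k^2+1)^2|v_k|^2,\qquad Y=\sum_k(k^2+1)|s_k|^2 .
\]
Odd and even $k$ are not coupled by $I_\beta$. The even part has $X\ge25\|v\|^2$ and $Y\ge5\|s\|^2$, so it satisfies \eqref{eq:c2}. We now keep only odd $k$.

The conditions $v'(0)=v'(1)=0$ give $\sum kv_k=0$. The sequence $((k^2+1)v_k)$ is thus orthogonal to $(k/(k^2+1))$, whose squared norm is
\[
\Sigma=\sum_{k\text{ odd}}\frac{k^2}{(k^2+1)^2}=\frac\pi8\tanh\frac\pi2+\frac{\pi^2}{16\cosh^2(\pi/2)}\in[0.4581,0.4582].
\]
For real $c_1,c_3$, Bessel's inequality then yields the sharp bound
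\begin{equation}\label{eq:bessel}
|c_1v_1+c_3v_3|^2\le\Gamma(c_1,c_3)\,X,\qquad\Gamma(c_1,c_3)=\frac{c_1^2}4+\frac{c_3^2}{100}-\frac1\Sigma\Big(\frac{c_1}4+\frac{3c_3}{100}\Big)^2 .
\end{equation}
In particular, $0.1135\le\Gamma(1,0)\le0.1136$ and $\Gamma(0.955,0.045)\le0.1023$.

The first projection of $(1+0.09\cos2\pi y)v$ is $0.955v_1+0.045v_3$. The rest of this function has norm at most $0.045|v_1|+1.09(\sum_{k\ge3}|v_k|^2)^{1/2}\le(0.0124X)^{1/2}$. Therefore
\begin{equation}\label{eq:c1}
|I_{0.09}|\le\Big(\frac{0.1023}2+\frac{0.0124}{10}\Big)^{1/2}\sqrt{XY}\le0.11445\,(X+Y).
\end{equation}

For the last claim of the theorem, take $v\neq0$ real with $v_1^2=\Gamma(1,0)X$. Take $s$ proportional to $\sin\pi y$, with $Y=X$ and $s_1v_1<0$. Then $D_R=\big(2\pi^2-R\sqrt{\Gamma(1,0)/2}\big)X$, which is negative for $R\ge82.9$.

\textit{Practical stability:} Since $0.11445\rho\le0.986$, inequalities \eqref{eq:c3}, \eqref{eq:c2} and \eqref{eq:c1} give
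\[
\|\nabla u\|^2+RI_{0.09}(u)\ge\mu\|u\|^2,\qquad\mu=0.028\pi^2 .
\]
Let $w=\frac{0.09R}{2\pi}\sin(2\pi y)\,e_1$, so that $\|w\|^2\le0.742$, and let $W=\frac12\|u-w\|^2$. Write $u=\alpha w+u^\perp$ with $u^\perp$ orthogonal to $w$. Differential inequalities are understood in the integrated sense of \eqref{eq:energy}. From \eqref{eq:weak} and \eqref{eq:energy},
\[
\dot W\le-\|\nabla u\|^2-RI_{0.09}(u)+4\pi^2\langle u,w\rangle\le-\mu\|u^\perp\|^2-4\pi^2\alpha(\alpha-1)\|w\|^2 .
\]
As $2W=\|u^\perp\|^2+(\alpha-1)^2\|w\|^2$, maximizing over $\alpha$ gives $\dot W+2\mu W\le4\pi^4\|w\|^2/(4\pi^2-\mu)$. Hence
\begin{equation}\label{eq:ball}
\limsup_{t\to\infty}\|u(t)-w\|^2\le\frac{4\times0.742}{3.972\times0.028}<27<5.2^2 .
\end{equation}

\textit{Convergence:} Let $\varphi$ be the orthogonal projection of $u$ on the span of $\sin\pi y\cos\pi x_2\,e_1$ and $\sin\pi y\sin\pi x_2\,e_1$. Both fields are orthogonal to $w$, so \eqref{eq:ball} gives $\|\varphi\|\le5.2$ for large $t$. Let $\delta=0.14$ and $V=E-\frac\delta2\|\varphi\|^2$. Then
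\[
\dot V\le-Q(u)-\delta\int u_1\,u\cdot\nabla\varphi_1,\qquad Q(u)=\|\nabla u\|^2-\delta\|\nabla\varphi\|^2+R\int(u_1-\delta\varphi_1)u_3 .
\]
The form $Q$ differs from $D_R$ only on the odd part of class $1$. There, with $Y_\delta=Y-2\delta|s_1|^2\ge0.86\,Y$, inequality \eqref{eq:bessel} gives
\[
\rho\,\Big|0.86\,v_1\bar s_1+\sum_{k\ge3}v_k\bar s_k\Big|\le\rho\Big(\frac{0.86\times0.1136}2+\frac1{1000}\Big)^{1/2}\sqrt{XY_\delta}\le0.962\,(X+Y_\delta).
\]
Combining this with \eqref{eq:c3} and \eqref{eq:c2}, we obtain
\[
\pi^{-2}Q(u)\ge\|u^{(0)}\|^2+0.065\|u^{(1)}\|^2+1.35\|u^{(2)}\|^2+0.277\|u^{(3)}\|^2 .
\]
When $\|\varphi\|\le5.2$, we have $\delta|\nabla\varphi_1|\le2\pi\delta\|\varphi\|\le0.464\pi^2$. As $\partial_1\varphi_1=0$, the pointwise quadratic form $\delta u_1\,u\cdot\nabla\varphi_1$ has norm at most $0.232\pi^2$. Since $\varphi$ has wavenumbers $(0,\pm\pi)$, its integral only couples the pairs of classes $(0,1)$, $(1,2)$, $(2,2)$ and $(3,3)$. With $Z=\big(\|u^{(1)}\|,\|u^{(0)}+u^{(2)}\|\big)^\top$, it follows that
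\[
\pi^{-2}\dot V\le-Z^\top\begin{bmatrix}0.065&-0.232\\-0.232&1\end{bmatrix}Z-0.045\|u^{(3)}\|^2 .
\]
The matrix is positive definite, because $0.232^2<0.054$. Since $0.86E\le V\le E$, exponential convergence follows as in Theorem~\ref{th:main}. Finally, $\|\varphi\|$ is continuous in time and $\|\varphi\|^2\le V/0.43$. For small initial data it therefore never reaches $5.2$, and $V(t)\le V(0)$ for all $t$. This is Lyapunov stability.
\end{proof}

\section{Conclusion}

We have shown that the Reynolds--Orr threshold is not the global stability threshold of any parallel flow in a channel or a circular pipe, nor of any Taylor--Couette flow. One functional, made of the energy and of a saturated function of finitely many local projections, covers all periods and all amplitudes. For plane Couette flow in some three-dimensional boxes, three projections give the explicit value $85$. It remains to obtain a numerical value for the uniform margin, for instance by optimizing over saturated functionals, and to treat ducts without rotational symmetry.

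\appendix

We use two classical results, for which we refer to \cite{galdi}. First, a weak solution of the steady Stokes system with no-slip walls and $H^j$ forcing in a compact box belongs to $H^{j+2}$, with a pressure in $H^{j+1}$. Second, the divergence on $\omega$ has a bounded right inverse $\mathcal B$ from the mean-zero functions of $L^2(\omega)$ to $H_0^1(\omega;\R^{d-n})$.

\subsection{Proof of Lemma~\ref{le:crit}}

For 1), choose $k_1$ with $k_1^2\ge2R_E\|S\|_\infty$. If $v\in\V_\xi$ is symmetric, incompressibility reads $\partial_yv_\nu=-i\xi\cdot v_h$ in a channel and $\partial_r(rv_\nu)=-i\xi rv_h$ in a pipe. Integrating from the inner wall or from the axis gives $\|v_\nu\|\le C|\xi|\|v\|$. By \eqref{eq:S}, $|\int_\omega\bar v\cdot Sv|\le C|\xi|\,|v|_\xi^2$, which provides $k_0$. If $v\in\K_0$, then $0=D^0(v)\ge D^0(Av)\ge\frac12|Av|_0^2$.

For 2), the numbers $|v^j|_{\xi^j}$ are bounded. Along a subsequence, $\xi^j\to\xi$, and $v^j\to v$ weakly in $H_0^1$ and strongly in $L^2$. Then $v\in\V_\xi$, $\|v\|=1$ and $D^\xi(v)\le0$, so $(\xi,v)\in\K$.

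For 3), $v$ is $D^\xi$-orthogonal to $\V_\xi$ because $D^\xi\ge0$. In a compact box where $u$ is periodic, $u$ is thus a weak solution of \eqref{eq:EL} with a periodic pressure. Stokes regularity, applied repeatedly, makes both smooth. We keep only the Fourier mode $\xi$ of the pressure. \hfill\rule{0.5em}{0.5em}

\subsection{Proof of Lemma~\ref{le:mean}}

We assume throughout that $\ell\ge\max(1,2/k_0)$.

\textit{Removal of the damped modes:} Define $u^\circ\in\V_M$ by its Fourier transform, equal to $\hat u-A\hat u$ for $|\xi|\le k_0$, to $\hat u$ for $k_0<|\xi|\le k_1$, and to $0$ otherwise. The fields $u^\circ$ and $u-u^\circ$ are orthogonal for $D$ and for $\|\nabla\cdot\|$. By Lemma~\ref{le:crit},
\begin{equation}\label{eq:circ}
\|\nabla(u-u^\circ)\|^2\le2D(u),\qquad D(u^\circ)\le D(u),\qquad\|\nabla u^\circ\|\le\|\nabla u\| .
\end{equation}

\textit{Local energy balance:} Let $D_h(u)=\int_{M\times\omega}h_\ell\,(|\nabla u|^2+R_E\,u\cdot Su)$. We claim that, with $C$ independent of $\ell$,
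\begin{equation}\label{eq:loc}
|D_h(u)|\le C\|\nabla u\|\,D(u)^{1/2}+C\ell^{-1}\|\nabla u\|^2 .
\end{equation}
By \eqref{eq:circ}, $|D_h(u)-D_h(u^\circ)|\le C\|\nabla u\|D(u)^{1/2}$, so it suffices to bound $D_h(u^\circ)$.

Let $f=\dv(h_\ell u^\circ)=\nabla h_\ell\cdot u^\circ_h$ and $\bar f=\int_\omega f\,dy$. Then $\|f\|\le C\ell^{-1}\|\nabla u\|$, and $f$ has spectrum in $\{|\xi|\le2k_1\}$. The function $\int_\omega u_h^\circ\,dy=\int_\omega(Au^\circ)_h\,dy$ has spectrum in $\{|\xi|\ge k_0\}$, so $\bar f$ has spectrum in $\{|\xi|\ge k_0/2\}$. Fix $\kappa\in C_c^\infty(\omega)$ with integral $1$ and set
\[
b=\big(\kappa\,\nabla_x\Delta_x^{-1}\bar f,\ \mathcal B(f-\kappa\bar f)\big).
\]
This field vanishes on the walls and $\dv b=f$. The bounds on the spectra give $\|\nabla b\|\le C\|f\|$. Hence $\tilde u=h_\ell u^\circ-b$ belongs to $\V_M$, and $\|\nabla\tilde u\|\le C\|\nabla u\|$. If $D(\cdot,\cdot)$ denotes the bilinear form of $D$, then \eqref{eq:h} and the bound on $b$ give
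\[
|D_h(u^\circ)-D(u^\circ,\tilde u)|\le C\ell^{-1}\|\nabla u\|^2 .
\]
Since $D\ge0$ on $\V_M$, we have $|D(u^\circ,\tilde u)|\le D(u^\circ)^{1/2}D(\tilde u)^{1/2}$. This proves \eqref{eq:loc}.

\textit{Choice of $\varphi_0$:} Let $\bar U$ be the mean of $U$ over $\omega$, and let $\eps'>0$. Choose a symmetric field $w\in C_c^\infty(\omega;\R^d)$, vanishing near the axis in a pipe, such that
\[
w_\nu=0,\qquad\int_\omega w_h=0,\qquad\|e\|_{L^4(\omega)}\le\eps',\quad\text{where }e=w-R_E(U-\bar U).
\]
For $i\le n$, integration in $y$ or in $r$ gives a normal field $W_i\in C_c^\infty(\omega;\R^{d-n})$, invariant under rotations in a pipe, with $\dv_yW_i=w_i$. Take $\chi\in C_c^\infty(\R^n)$ with integral $1$ and set
\[
\varphi_0(x,y)=\chi(x)w(y)-\sum_{i\le n}\partial_i\chi(x)\,\big(0,W_i(y)\big).
\]
Then $\varphi_0$ belongs to $\D$, is symmetric, and satisfies $\int_{\R^n}\varphi_0\,dx=w$.

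\textit{Proof of \eqref{eq:far}:} The fields $\psi$ and $\Lambda\psi$ are symmetric, with spectrum in $\{|\xi|\le k_0/2\}$. Hence $u^\circ[\psi]=u^\circ[\Lambda\psi]=0$, and \eqref{eq:far} follows from \eqref{eq:young} and \eqref{eq:circ}.

\textit{Proof of \eqref{eq:stress}:} By Fubini's theorem,
\[
\int_Mh\,B[\psi]\,dx=\int_{M\times\omega}(u\otimes u):(h_\ell*\nabla\varphi_0).
\]
Since $\int\nabla\varphi_0\,dx=\nabla w$, inequality \eqref{eq:h} gives $|h_\ell*\nabla\varphi_0-h_\ell\nabla w|\le C_0/\ell$, where $C_0$ depends on $\varphi_0$. Moreover $\nabla w=R_E\nabla U+\nabla e$. An integration by parts, followed by the embedding $H_0^1(\omega)\subset L^4(\omega)$ at each $x$, gives
\[
\Big|\int h_\ell\,(u\otimes u):\nabla e\Big|=\Big|\int e\cdot\big(h_\ell\,u\cdot\nabla u+(u\cdot\nabla h_\ell)u\big)\Big|\le C\eps'\|\nabla u\|^2,
\]
with $C$ independent of $w$ and $\ell$. Consequently,
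\[
\int_Mh\,B[\psi]\,dx\le-\int_{M\times\omega}h_\ell|\nabla u|^2+D_h(u)+C\big(\eps'+C_0\ell^{-1}\big)\|\nabla u\|^2 .
\]
Insert \eqref{eq:loc} and apply Young's inequality to $\|\nabla u\|D(u)^{1/2}$. Choosing first $\eps'$ small and then $\ell_0$ large gives \eqref{eq:stress}. \hfill\rule{0.5em}{0.5em}

\begin{thebibliography}{99}
\bibitem{bgs} M. Barreau, F. Gouaisbaut and A. Seuret. Practical stability analysis of a drilling pipe under friction with a PI-controller. arXiv:1904.10658, 2019.
\bibitem{busse} F. H. Busse. A property of the energy stability limit for plane parallel shear flow. \emph{Arch. Ration. Mech. Anal.}, 47, 1972.
\bibitem{darrow} D. Darrow, E. Carlson and D. Goluskin. Quartic Lyapunov functions for global fluid stability. arXiv:2606.18232, 2026.
\bibitem{dc} C. R. Doering and P. Constantin. Energy dissipation in shear driven turbulence. \emph{Phys. Rev. Lett.}, 69, 1992.
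\bibitem{ep} A. Eliassen and E. Palm. On the transfer of energy in stationary mountain waves. \emph{Geofys. Publ.}, 22, 1961.
\bibitem{fgc} F. Fuentes, D. Goluskin and S. Chernyshenko. Global stability of fluid flows despite transient growth of energy. \emph{Phys. Rev. Lett.}, 128, 2022. arXiv:1911.09079.
\bibitem{galdi} G. P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}. Springer, 2nd edition, 2011.
\bibitem{gc} P. Goulart and S. Chernyshenko. Global stability analysis of fluid flows using sum-of-squares. \emph{Physica D}, 241, 2012. arXiv:1101.1043.
\bibitem{iligaray} V. Iligaray, D. Aballay and F. Fuentes. Improved global stability bounds for two-dimensional plane Poiseuille flow. arXiv:2604.23915, 2026.
\bibitem{joseph66} D. D. Joseph. Nonlinear stability of the Boussinesq equations by the method of energy. \emph{Arch. Ration. Mech. Anal.}, 22, 1966.
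\bibitem{josephbook} D. D. Joseph. \emph{Stability of Fluid Motions I}. Springer, 1976.
\bibitem{carmi} D. D. Joseph and S. Carmi. Stability of Poiseuille flow in pipes, annuli, and channels. \emph{Quart. Appl. Math.}, 26, 1969.
\bibitem{kaiser} R. Kaiser, A. Tilgner and W. von Wahl. A generalized energy functional for plane Couette flow. \emph{SIAM J. Math. Anal.}, 37, 2005.
\bibitem{orr} W. M'F. Orr. The stability or instability of the steady motions of a perfect liquid and of a viscous liquid. Part II. \emph{Proc. Roy. Irish Acad. A}, 27, 1907.
\bibitem{rantzer} A. Rantzer. On the Kalman--Yakubovich--Popov lemma. \emph{Systems Control Lett.}, 28, 1996.
\bibitem{romanov} V. A. Romanov. Stability of plane-parallel Couette flow. \emph{Funct. Anal. Appl.}, 7, 1973.
\bibitem{serrin} J. Serrin. On the stability of viscous fluid motions. \emph{Arch. Ration. Mech. Anal.}, 3, 1959.
\bibitem{sg} A. Seuret and F. Gouaisbaut. Hierarchy of LMI conditions for the stability analysis of time-delay systems. \emph{Systems Control Lett.}, 81, 2015.
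\bibitem{villani} C. Villani. Hypocoercivity. \emph{Mem. Amer. Math. Soc.}, 202, 2009.
\end{thebibliography}

\end{document}
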